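\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\mathsf{supp}}
\newcommand{\conv}{\mathsf{conv}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title{Balancing via Spectral Feedback:\\ Translation-Invariant Prefix Koml\'os and\\ Erd\H{o}s's Problem on Arithmetic Progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The strong Koml\'os conjecture asks for signs that keep every prefix sum of a sequence of unit vectors bounded in $\ell_\infty$. It is false in general. We prove that it holds for every translation-invariant matrix, even one with infinitely many rows and columns.

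\smallskip
The main example is arithmetic progressions. Erd\H{o}s asked in 1966 how slowly $h$ can grow if a single coloring of the integers has discrepancy $O(h(d))$ on all progressions of difference $d$. We show that every $h$ with $\sum_d h(d)^{-2}<\infty$ works. This gives $h(d)=d^{1/2+o(1)}$, which improves Beck's $d^{8+\eps}$ and matches the exponent in Roth's lower bound.

\smallskip
For nondecreasing $h$, convergence of this series is also necessary for there to be exponentially many such colorings, and for every sequence in $[-1/2,1/2]$ to admit a rounding with these errors. We also obtain tight bounds for progressions of difference at most $k$, and for progressions in boxes with arbitrary side lengths.

\smallskip
The proof feeds past rounding errors back through a filter whose logarithmic integral is controlled by the squared column norm of the matrix.
\end{abstract}

\section{Introduction}

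Discrepancy theory asks how evenly a collection of objects can be split in two. For a matrix $A\in\R^{m\times n}$ with columns $v_1,\dots,v_n$, one seeks a \emph{coloring} $f\in\{-1,1\}^n$ that makes $\|Af\|_\infty$ small. In the \emph{prefix} version, one coloring must balance every initial segment of the columns:
\[
\mathsf{pdisc}(A):=\min_{f\in\{-1,1\}^n}\ \max_{t\le n}\ \Big\|\sum_{j\le t}f(j)v_j\Big\|_\infty .
\]

\head{The Koml\'os Problem and Its Prefix Version.}
Suppose that the columns have Euclidean norm at most $1$. Banaszczyk proved an $O(\sqrt{\log n})$ bound for the discrepancy \cite{Ban98}, and later for the prefix discrepancy \cite{Ban12}. Bansal and Jiang \cite{BJ25} improved the first bound to $\widetilde O(\log^{1/4}n)$. They asked whether the second can be improved too, in the Koml\'os setting or in the Beck-Fiala setting of sparse $0/1$ columns.

Guo, Fang and Lu \cite{GFL26} have since proved the Koml\'os conjecture that the discrepancy is $O(1)$, and Karingula and Lovett \cite{KL26} gave an elementary proof. Its prefix analogue, the \emph{strong Koml\'os conjecture} \cite{BJMSS22}, is false: Kintali \cite{Kin26} found matrices with $\mathsf{pdisc}(A)=\Omega(\sqrt{\log m})$ (see also \cite{Hol26}). So a prefix bound that is free of both $m$ and $n$ must use some structure of the matrix.

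\head{Erd\H{o}s's Problem.}
A classical problem that calls for such a bound is due to Erd\H{o}s \cite{Erd66} (see also \cite[Problem 177]{Blo}). How small can $h$ be, if some $f:\N\to\{-1,1\}$ satisfies
\[
\Big|\sum_{n\in P}f(n)\Big|\le h(d)\qquad\text{for every finite arithmetic progression $P$ of difference $d$?}
\]
The bound may not depend on the length or the position of $P$. This is a prefix problem with infinitely many rows and columns. There is a row for each residue class modulo each $d$, scaled by $1/h(d)$, and every column has squared norm $\sum_d h(d)^{-2}$.

\head{Previous Results.}
Cantor, Erd\H{o}s, Schreiber and Straus showed that $h(d)=O(d!)$ is possible \cite{Erd66}. The best published bound that we know of is Beck's $d^{8+\eps}$ \cite{Bec17}. In the other direction, Roth \cite{Rot64} showed that every coloring has discrepancy $\Omega(\sqrt k)$ on some progression of difference at most $k$. For progressions inside $[N]$, Matou\v{s}ek and Spencer \cite{MS96} matched Roth's $\Omega(N^{1/4})$ bound.

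The general prefix theorems do not reach Roth's bound, even if we only consider differences $d\le k$. Banaszczyk's theorem gives $O(\sqrt{k\log N})$ on $[N]$, which grows with $N$. The B\'ar\'any-Grinberg theorem \cite{BG81} gives $O(k^2)$. The recent Euclidean Steinitz-Bergstr\"om theorem \cite{OAI26} bounds prefix sums of unit vectors in $\R^m$ by $O(\sqrt m)$ in $\ell_2$, and gives $O(k^{3/2})$.

\subsection{Our Contributions}

We view the rows of a matrix as functions $a:\Z\to\R$. A set of rows is \emph{translation-invariant} if, together with $a$, it contains $a(\cdot-r)$ for every $r\in\Z$. Define the nondecreasing function
\[
\omega(0)=0,\qquad \omega(t)=\sqrt{t\,(1+\log(1/t))}\ \ \text{ for }0<t\le 1,\qquad \omega(t)=1\ \ \text{ for }t>1 .
\]

\head{The Strong Koml\'os Bound under Translation Invariance.}
Our main result also allows us to round a given fractional sequence $x$. The discrepancy problem is the case $x=0$.

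\begin{theorem}[Translation-invariant prefix Koml\'os]\label{thm:main}
There is an absolute constant $C$ with the following property. Let $\mathcal A$ be a translation-invariant set of rows with $\sum_{a\in\mathcal A}a(n)^2\le1$ for all $n\in\Z$. Then for every $x:\Z\to[-1/2,1/2]$ there is $f:\Z\to\{-1,1\}$ such that, for all $a\in\mathcal A$ and all finite intervals $I\subset\Z$,
\[
\Big|\sum_{n\in I}a(n)\big(f(n)-x(n)\big)\Big|\ \le\ C\,\omega\Big(\sum_{n\in I}a(n)^2\Big)\ \le\ C .
\]
\end{theorem}
In particular, circulant matrices with unit columns have prefix discrepancy $O(1)$.

\head{Arithmetic Progressions: Attaining Roth's Exponent.}
Theorem \ref{thm:main} gives the following bound for Erd\H{o}s's problem.

\begin{theorem}[Arithmetic progressions]\label{thm:ap}
Let $\mathcal D\subseteq\N$, and let $h:\mathcal D\to(0,\infty)$ satisfy $\sum_{d\in\mathcal D}h(d)^{-2}\le1$. For every $x:\Z\to[-1/2,1/2]$ there is $f:\Z\to\{-1,1\}$ such that every finite progression $P$ of difference $d\in\mathcal D$ satisfies
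\[
\Big|\sum_{n\in P}\big(f(n)-x(n)\big)\Big|\ \le\ C\,h(d)\,\omega\big(|P|/h(d)^2\big)\ \le\ C\,h(d).
\]
\end{theorem}
Two choices of $h$ are of particular interest.
\begin{itemize}
\item A single coloring of $\Z$ has discrepancy $O(\sqrt{d\log d}\,\log\log d)$ on all progressions of difference $d\ge3$. By Roth's theorem, the exponent in Erd\H{o}s's problem is therefore exactly $1/2$.
\item For any $k$ prescribed differences, some coloring of $\Z$ has discrepancy $O(\sqrt k)$. This is the Beck-Fiala bound for all prefixes at once. It is tight for the differences $1,\dots,k$.
\end{itemize}

\head{A Sharp Criterion.}
The series in Theorem \ref{thm:ap} marks an exact threshold. Given $h$, call a function $g$ on an interval of $\Z$ \emph{$C$-balanced} if $|\sum_{n\in P}g(n)|\le Ch(d)$ for every $d$ and every finite progression $P$ of difference $d$ in that interval.

\begin{theorem}[Convergence criterion]\label{thm:criterion}
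For nondecreasing $h:\N\to[1,\infty)$, the following are equivalent.
\begin{enumerate}
\item[(a)] $\sum_d h(d)^{-2}<\infty$.
\item[(b)] There is $C$ such that every $x:\Z\to[-1/2,1/2]$ has a coloring $f$ with $f-x$ being $C$-balanced.
\item[(c)] There are $C,c>0$ such that, for infinitely many $N$, at least $2^{cN}$ colorings of $[N]$ are $C$-balanced.
\end{enumerate}
\end{theorem}
For example, (b) and (c) fail for $h(d)\asymp\sqrt{d\log d}$, and hold for $h(d)\asymp\sqrt{d}\,(\log d)^{1/2+\eps}$.

\head{Progressions in Boxes.}
Fox, Xu and Zhou \cite{FXZ24} proved the lower bound in the next theorem, and an upper bound that is larger by a logarithmic factor. Li and Nikolov \cite{LN25} reduced this gap. The length-dependent estimate in Theorem \ref{thm:ap} closes it.

\begin{theorem}[Boxes]\label{thm:box}
The discrepancy of the arithmetic progressions in $[N_1]\times\dots\times[N_s]$ is
\[
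\Theta_s\Big(\max_{S\subseteq[s]}\Big(\prod_{i\in S}N_i\Big)^{1/(2|S|+2)}\Big).
\]
\end{theorem}
The case $s=1$ is the theorem of Roth and of Matou\v{s}ek and Spencer.

\head{What We Do Not Prove.}
Our results do not improve Banaszczyk's prefix bound for arbitrary matrices. Also, Theorem \ref{thm:criterion} does not exclude a few exceptional colorings below the threshold. So for the existence of a single coloring, a gap of about $\sqrt{\log d}$ to Roth's bound remains. See Section \ref{sec:conclusion}.

\subsection{Our Approach in a Nutshell}

A sign enters every later prefix sum, so the matrix of all prefixes has columns of unbounded norm. We therefore let each sign be partly cancelled by the following ones. We write $f-x=q*y$, where $q$ is a causal filter with $q(0)=1$. In the variables $y$, the prefix constraints that we need form a Koml\'os instance, provided that $\widehat q$ is small at the frequencies where the rows resonate.

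By Szeg\H{o}'s formula, the price of making $\widehat q$ small on a set is a logarithmic integral. The key point is that for the translates of one row, this price is at most a constant times their contribution to the squared column norm. The prices add up over different rows. So the Koml\'os hypothesis pays for a single filter that serves all rows.

\head{Relation to Earlier Ideas.}
Error feedback is classical in $\Sigma\Delta$ quantization \cite{DD03,Gun03}, and so is its logarithmic-integral constraint \cite{GC89}. The signing step builds on \cite{GFL26}, through the splitting argument of \cite{KL26}. Fisher information is used for such steps in \cite{SV26,AS26}. To our knowledge, \cite{OAI26} also signs vectors against offsets predicted by a linear filter, and we claim no novelty for that idea. Charging dyadic blocks by their Gaussian tails goes back to \cite{MS96}. What is new here is the filter of Lemma \ref{lem:filter}, its use with a random grid to obtain bounds free of both dimensions, and the converse in Theorem \ref{thm:criterion}.

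\head{Organization.}
Section \ref{sec:overview} gives notation and an overview. Section \ref{sec:signing} proves a signing theorem that allows feedback, and Section \ref{sec:main} uses it to prove Theorem \ref{thm:main}. Theorems \ref{thm:ap} and \ref{thm:box} are proved in Section \ref{sec:ap}, and Theorem \ref{thm:criterion} in Section \ref{sec:criterion}. We end with open questions in Section \ref{sec:conclusion}.

\section{Preliminaries and Overview of Our Approach}\label{sec:overview}

\head{Notation.}
Let $\T=\R/\Z$ with Lebesgue measure, let $\|\theta\|_\T$ be the distance from $\theta$ to $\Z$, and let $e(\theta)=\exp(2\pi i\theta)$. For $u\in\ell_2(\Z)$ put $\widehat u(\theta)=\sum_nu(n)e(n\theta)$. The kernel $S_L(\theta)=\sum_{l=0}^{L-1}e(l\theta)$ satisfies
\begin{equation}\label{eq:kernel}
|S_L(\theta)|\le\frac1{2\|\theta\|_\T}\ \text{ for all }\theta,\qquad\quad |S_L(\theta)|\ge\frac{2L}\pi\ \text{ if }\|\theta\|_\T\le\frac1{2L}.
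\end{equation}
For a distribution $P$ on $\R^k$, let $\Delta(P,v)$ be the total variation distance between $P$ and its translate by $v$. Logarithms are natural.

\subsection{Standard Facts}

\begin{fact}[Outer functions, see {\cite[Chapter 17]{Rud87}}]\label{fact:outer}
Let $\Phi:\T\to[1,\infty]$ be even and measurable, with $\Lambda:=\int\log\Phi<\infty$. There is a real sequence $q\in\ell_2(\Z)$, vanishing for $n<0$, with $q(0)=1$ and $|\widehat q|^2=\exp(\Lambda)/\Phi$ almost everywhere.
\end{fact}

\begin{fact}[Fej\'er-Riesz]\label{fact:fr}
Let $\Phi\ge1$ be an even trigonometric polynomial. There is a finitely supported real sequence $Q$, vanishing for $n<0$, with $|\widehat Q|^2=\Phi$ and $Q(0)=\exp(\frac12\int\log\Phi)$.
\end{fact}

We also use Pr\'ekopa's theorem that marginals of log-concave functions are log-concave \cite{Pre73}.

\subsection{Main Ideas Behind the Analysis}

Consider the progressions of one difference $d$, with a large tolerance $h$. Think of $y$ as white noise and of the coloring as $q*y$.

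\head{Long Progressions.}
By \eqref{eq:kernel}, the sum of $q*y$ over any progression of difference $d$ has variance at most $\int|\widehat q(\theta)|^2\|d\theta\|_\T^{-2}d\theta$. This is $O(h^2)$ if
\[
|\widehat q(\theta)|^2\lesssim\frac1{1+h^{-4}\|d\theta\|_\T^{-2}} .
\]
The logarithm of the denominator has integral $O(h^{-2})$. We can therefore multiply the denominators for all $d$, and Fact \ref{fact:outer} gives a bounded filter as long as $\sum_dh(d)^{-2}$ is bounded.

\head{Avoiding the Union Bound.}
A variance bound is not enough, as there are infinitely many progressions. We impose a hard constraint on each residue class, once every $h^2$ terms. After dividing by $h$, these constraints contribute $O(h^{-2})$ to the squared norm of a column, on average over the position of the grid. So they again form a Koml\'os instance.

\head{Short Progressions.}
Between two grid points we use dyadic blocks. Their tolerances must be summable, which makes their columns too long for the Koml\'os theorem. But a short block rarely comes near its tolerance. The signing theorem below discounts its cost by the corresponding Gaussian tail.

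\section{A Signing Theorem with Feedback}\label{sec:signing}

In the following theorem the family of constraints may be random, and short constraint vectors are discounted. Each sign may also be shifted by an amount that depends on the earlier variables.

\begin{theorem}[Signing with feedback]\label{thm:signing}
There is an absolute constant $c_0\in(0,1)$ with the following property. Let $K\subset\R^N$ be a symmetric convex body. Let $\F$ be a random finite family of nonzero vectors in $\R^N$ such that
\begin{enumerate}
\item[(i)] for every outcome, $K$ contains all $y$ with $|\langle a,y\rangle|\le2$ for all $a\in\F$;
\item[(ii)] for every $j\in[N]$, $\ \E\sum_{a\in\F}a(j)^2\exp(-c_0/\|a\|_2^2)\le c_0$.
\end{enumerate}
Then for any functions $g_j:\R^{j-1}\to[-3/4,3/4]$ there is $y\in K$ with
\[
y_j-g_j(y_1,\dots,y_{j-1})\in\{-1,1\}\qquad\text{for all }j\in[N].
\]
\end{theorem}

We will construct a distribution on $K$ that changes little under coordinate shifts, and then apply the next lemma. It is the balancing lemma of \cite{KL26} with offsets added, and its proof is in Appendix \ref{app:split}.

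\begin{lemma}\label{lem:split}
Let $P$ be a finitely supported distribution on $\R^k$ with mean $\mu$. Let $v_1,\dots,v_N\in\R^k$ satisfy $\Delta(P,\frac92v_j)\le\frac19$, and let $g_j:\R^{j-1}\to[-3/4,3/4]$ be arbitrary. Then there are reals $y_j$ with $y_j-g_j(y_1,\dots,y_{j-1})\in\{-1,1\}$ and $\mu+\sum_jy_jv_j\in\conv(\supp P)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:signing}]
Fix an outcome $\F$, and let $\sigma=30$. For $|t|<1$, put
\[
\psi(t)=\frac{u^4}{1-u},\qquad\text{where }u=\max(2|t|-1,0),
\]
and put $\psi(t)=\infty$ for $|t|\ge1$. The function $\psi$ is even and convex, and vanishes on $[-1/2,1/2]$. On $(-1,1)$ it is $C^2$, and $\psi''$ is nondecreasing in $|t|$. The functions $e^{-\psi}$, $\psi'e^{-\psi}$, $(\psi')^2e^{-\psi}$ and $\psi''e^{-\psi}$ all tend to $0$ at $\pm1$.

Let $p_\F$ be the probability density proportional to $e^{-V}$, where
\[
V(y)=\frac{\|y\|_2^2}{2\sigma^2}+\sum_{a\in\F}\psi(\langle a,y\rangle).
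\]
It is even and $C^2$, and by (i) it is supported in $K/2$. Since $\int\partial_j^2p_\F=0$, a sample $Y$ from $p_\F$ satisfies
\begin{equation}\label{eq:fisher}
\E(\partial_jV(Y))^2=\E\,\partial_j^2V(Y)=\frac1{\sigma^2}+\sum_{a\in\F}a(j)^2\,\E\,\psi''(\langle a,Y\rangle).
\end{equation}

\head{The Cost of One Constraint.}
Fix $a\in\F$, and let $s=\sigma\|a\|_2$. The density of $\langle a,Y\rangle$ is proportional to $e^{-t^2/2s^2-\psi(t)}G(t)$, where $G$ is obtained by integrating the remaining factors over $a^\perp$. By Pr\'ekopa's theorem, $G$ is log-concave. It is also even, and hence nonincreasing in $|t|$. As $\psi''$ is nondecreasing in $|t|$, Chebyshev's association inequality shows that removing $G$ can only increase the mean of $\psi''$. Thus
\[
\E\,\psi''(\langle a,Y\rangle)\le\frac{\int_{-1}^1\psi''(t)e^{-t^2/2s^2-\psi(t)}dt}{\int_{-1}^1e^{-t^2/2s^2-\psi(t)}dt}
\le\frac{e^{-1/8s^2}\int_{-1}^1\psi''e^{-\psi}}{\min(1,s)/2}\le C_1e^{-1/16s^2}
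\]
for an absolute constant $C_1$. Set $c_0=\min\{1/(16\sigma^2),\,1/(900C_1)\}$. By (ii), the average of \eqref{eq:fisher} over $\F$ is at most $2/900$.

\head{Shifting the Mixture.}
The mean of an integrable random vector in $\R^N$ lies in the convex hull of its values. So we may assume that $\F$ has finitely many outcomes, without affecting (i) or (ii). Let $p$ be the average of the densities $p_\F$, and let $\mathbf e_j$ be the $j$th coordinate vector. By the triangle inequality and Cauchy-Schwarz,
\[
\Delta\big(p,\tfrac92\mathbf e_j\big)\le\frac94\,\E_\F\int|\partial_jp_\F|\le\frac94\sqrt{\frac2{900}}<\frac19 .
\]
Round a sample from $p$ to the nearest point of $(2M)^{-1}\Z^N$. For a large integer $M$, the resulting distribution $P$ is finitely supported in $K$. It has mean $0$ by symmetry. Rounding commutes with the shift by $\frac92\mathbf e_j$, so $\Delta(P,\frac92\mathbf e_j)\le\frac19$. Lemma \ref{lem:split} with $v_j=\mathbf e_j$ now gives the required $y\in\conv(\supp P)\subseteq K$.
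\end{proof}

\section{Prefix Discrepancy of Translation-Invariant Matrices}\label{sec:main}

We will derive Theorem \ref{thm:main} from the following finite statement. Throughout this section, $\eps:=c_0/25000$.

\begin{proposition}\label{prop:finite}
Let $w_1,\dots,w_k$ be nonzero real sequences on $\Z$, where $w_i$ has period $d_i$. Let $m_i=\sum_{0\le n<d_i}w_i(n)^2$, and suppose that $\sum_im_i\le\eps$. For every $N$ and $x:[N]\to[-1/2,1/2]$ there is $f:[N]\to\{-1,1\}$ such that
\[
\Big|\sum_{n\in I}w_i(n-r)\big(f(n)-x(n)\big)\Big|\le C_2\,\omega\Big(\sum_{n\in I}w_i(n-r)^2\Big)
\]
for all $i\in[k]$, all $r\in\Z$ and all intervals $I\subseteq[N]$. Here $C_2$ is an absolute constant.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Proposition \ref{prop:finite}]
Each pair $(a,I)$ imposes a closed condition on $f$ in the compact space $\{-1,1\}^\Z$. So it suffices to satisfy finitely many of them. After a translation, their intervals lie in some $[N]$. Their rows lie in finitely many orbits under translation. Choose a representative $w$ of each of these orbits.

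If $w$ has least period $d$, then it has $d$ distinct translates. These contribute $\sum_{0\le n<d}w(n)^2$ to the squared norm of each column.

If $w$ has no period, then all its translates are distinct, and they contribute $\sum_nw(n)^2$. The chosen conditions involve only the values of $w$ on some finite interval. Replace $w$ by the periodic extension of its restriction to that interval. The conditions are unchanged, and the sum of squares over one period is at most $\sum_nw(n)^2$.

After discarding zero sequences, we have periodic sequences with $\sum_im_i\le1$. Apply the proposition to their multiples by $\sqrt\eps$. Since $\omega$ is nondecreasing, the theorem follows with $C=C_2/\sqrt\eps$.
\end{proof}

\subsection{The Filter}

\head{The Clock of a Row.}
Fix one of the sequences, and write $w,d,m$ for $w_i,d_i,m_i$. We measure time by the accumulated sum of squares. Let $\tau(0)=0$ and $\tau(n+1)=\tau(n)+w(n)^2$ for all $n\in\Z$. The cells $B_n=[\tau(n),\tau(n+1))$ partition $\R$, and $\tau(n+d)=\tau(n)+m$.

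For a bounded interval $J\subset\R$, define the \emph{piece}
\[
w_J(n)=w(n)\,\frac{|J\cap B_n|}{|B_n|},
\]
with $w_J(n)=0$ if $w(n)=0$. Pieces are additive in $J$, and
\begin{equation}\label{eq:piece}
\|w_J\|_2^2\le\sum_n|J\cap B_n|=|J|,\qquad\quad w_{J+m}(n)=w_J(n-d).
\end{equation}
For a filter $q$, let $c_J(j)=\sum_nw_J(n)q(n-j)$. By Plancherel, $\|c_J\|_2^2=\int|\widehat{w_J}|^2|\widehat q|^2$.

\begin{lemma}[One filter for all rows]\label{lem:filter}
There is a real sequence $q$, vanishing for $n<0$, with $q(0)=1$ and $\sum_{n\ge1}q(n)^2\le176\eps$, such that for every $i\in[k]$ and every bounded interval $J$,
\[
\|c_J\|_2^2\le\min(2|J|,\,17).
\]
\end{lemma}

\begin{proof}
For a fixed $i$, let $u$ be the restriction of $w$ to $\{0,\dots,d-1\}$. For $b\in\Z/d\Z$, let $I_b\subseteq\T$ be the closed arc of length $1/d$ centered at $b/d$. Let $V_b=\max_{I_b}|\widehat u|^2$, which is positive as $u\neq0$. We have
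\[
V_b\le d\int_{I_b}|\widehat u|^2+2\int_{I_b}|\widehat u|\,|\widehat u'| .
\]
Since $\|\widehat u\|_2^2=m$ and $\|\widehat u'\|_2\le2\pi d\sqrt m$, summing over $b$ gives
\begin{equation}\label{eq:Vb}
\sum_bV_b\le(1+4\pi)\,dm\le14\,dm .
\end{equation}
Define $\Phi_i(\theta)=1+V_b^2/\|d\theta\|_\T^2$ for $\theta\in I_b$. This function is even. We substitute $\theta=(b+t)/d$, and use $\int_\R\log(1+V^2/t^2)\,dt=2\pi V$ together with \eqref{eq:Vb}, to get
\[
\int_\T\log\Phi_i=\frac1d\sum_b\int_{-1/2}^{1/2}\log\Big(1+\frac{V_b^2}{t^2}\Big)dt\le88\,m_i .
\]

Now apply Fact \ref{fact:outer} to $\Phi=\prod_i\Phi_i$, for which $\Lambda\le88\eps\le\log2$. The resulting filter satisfies
\[
|\widehat q|^2\le2/\Phi_i\le2\ \ \text{ for every }i,\qquad\quad\sum_{n\ge1}q(n)^2\le\exp(\Lambda)-1\le176\eps .
\]
By \eqref{eq:piece}, this already gives $\|c_J\|_2^2\le2|J|$.

For the other bound, first let $J=[lm,(l+L)m)$ consist of $L$ full periods. Then $|\widehat{w_J}(\theta)|=|\widehat u(\theta)|\,|S_L(d\theta)|$, and by \eqref{eq:kernel},
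\[
\|c_J\|_2^2\le\int_\T\frac{|\widehat u(\theta)|^2}{4\|d\theta\|_\T^2}\cdot\frac2{\Phi_i(\theta)}\,d\theta\le\frac1{2d}\sum_b\int_\R\frac{V_b}{t^2+V_b^2}\,dt=\frac\pi2 .
\]
A general $J$ is the disjoint union of at most one such interval and at most two intervals of length at most $m\le1$. Hence $\|c_J\|_2\le\sqrt{\pi/2}+2\sqrt2<\sqrt{17}$.
\end{proof}

\subsection{The Constraints}

Extend $y\in\R^N$ by zero outside $[N]$, and define
\[
p(n)=\sum_{j<n}q(n-j)y_j,\qquad\quad z(n)=y_n+p(n)=(q*y)(n).
\]
Note that $p(n)$ depends only on $y_1,\dots,y_{n-1}$, and that $z(n)=0$ for $n\le0$. We will arrange that $z=f-x$ on $[N]$.

\head{The Body.}
Let $R=2\sqrt{2/c_0}$. Let $K$ be the set of $y\in[-R,R]^N$ such that $|p(n)|\le1/4$ for all $n\in[N]$, and
\begin{equation}\label{eq:goal}
\Big|\sum_{n\in I}w_i(n-r)z(n)\Big|\le C_2\,\omega\Big(\sum_{n\in I}w_i(n-r)^2\Big)
\end{equation}
for all $i$, all $0\le r<d_i$ and all intervals $I\subseteq[N]$. The constant $C_2$ is fixed in Lemma \ref{lem:chain}. If the right side of \eqref{eq:goal} is zero, then the left side vanishes identically. So $K$ is a symmetric convex body.

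\head{The Random Family.}
For a row $(i,r)$, with clock $\tau$, define the linear function of $y$
\[
Z(J)=\sum_nw_J(n-r)z(n)=\sum_{j=1}^Nc_J(j-r)\,y_j .
\]
The times $1,\dots,N$ correspond to the clock interval $[\gamma_0,\gamma_1)$, where $\gamma_0=\tau(1-r)$ and $\gamma_1=\tau(N+1-r)$. Note that $\gamma_1\le\gamma_0+N$. Let $\Gamma=[\gamma_0-1,\gamma_1]$.

Put $b_\ell=A\,2^{-\ell/2}\sqrt{\ell+1}$, where $A^2=(2\log4)/c_0\ge1$. Let $\ell_*$ be a large integer, which is also fixed in Lemma \ref{lem:chain}. Draw $\alpha$ uniformly from $[0,1)$. The family $\F$ consists of the nonzero coefficient vectors of the following linear functions of $y$.
\begin{enumerate}
\item \emph{Coordinates:} $2y_j/R$, for $j\in[N]$.
\item \emph{Feedback:} $8p(n)$, for $n\in[N]$.
\item \emph{Long windows:} $Z([\beta-N,\beta))$, for every row $(i,r)$ and every $\beta\in(\alpha+\Z)\cap\Gamma$.
\item \emph{Dyadic blocks:} $Z(J)/b_\ell$, for every row $(i,r)$, every level $0\le\ell\le\ell_*$, and every interval $J=[\beta-2^{-\ell},\beta)\subseteq\Gamma$ with $\beta\in\alpha+2^{-\ell}\Z$.
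\end{enumerate}

\subsection{The Analysis}

We verify the two hypotheses of Theorem \ref{thm:signing}.

\begin{lemma}[The constraints control all intervals]\label{lem:chain}
For a suitable absolute constant $C_2$ and all sufficiently large $\ell_*$, hypothesis (i) holds for every $\alpha$.
\end{lemma}

\begin{proof}
Suppose that all the functions above are at most $2$ in absolute value. Then $|y_j|\le R$ and $|p(n)|\le1/4$, so $|z(n)|\le R+1$ for all $n\le N$. Fix a row $(i,r)$.

Let $J\subseteq\Gamma$ be a half-open interval with $0<|J|\le1$, and consider the maximal dyadic blocks inside $J$. There are at most two on each level, and their levels satisfy $2^{-\ell}\le|J|$. The rest of $J$ is a union of at most two intervals of length at most $2^{-\ell_*}$. We bound these two by \eqref{eq:piece} and Cauchy-Schwarz, noting that their pieces involve only times $n\le N$. This gives
\begin{equation}\label{eq:short}
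|Z(J)|\le4\sum_{\ell:\,2^{-\ell}\le|J|}b_\ell+\delta\le O(\omega(|J|))+\delta,\qquad\text{where }\delta:=2^{1-\ell_*/2}(R+1)\sqrt N .
\end{equation}
The function $\omega$ takes finitely many values in \eqref{eq:goal}. Choose $\ell_*$ so that $\delta$ is at most every positive one among them, and at most $1$.

The sum in \eqref{eq:goal} equals $Z(J)$ for an interval $J=[\gamma,\gamma')$ with $\gamma_0\le\gamma\le\gamma'\le\gamma_1$ and $|J|=\sum_{n\in I}w_i(n-r)^2$. If $|J|\le1$, then \eqref{eq:short} proves \eqref{eq:goal}.

If $|J|>1$, it suffices to show that $|Z([\gamma_0,\gamma))|=O(1)$ for every $\gamma\in[\gamma_0,\gamma_1]$. Let $\beta$ be the largest point of $\alpha+\Z$ with $\beta\le\gamma$. Then $\beta\in\Gamma$ and $\beta-N\le\gamma_0$. Since $z$ vanishes at times $n\le0$,
\[
Z([\gamma_0,\gamma))=Z([\beta-N,\beta))+Z([\beta,\gamma)).
\]
The first term is a long window, so it is at most $2$ in absolute value. The second is $O(1)$ by \eqref{eq:short}.
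\end{proof}

\begin{lemma}[The columns are short]\label{lem:cost}
Hypothesis (ii) holds.
\end{lemma}

\begin{proof}
Fix $j\in[N]$. The coordinates contribute at most $4/R^2=c_0/2$. By Lemma \ref{lem:filter}, the feedback constraints contribute at most $64\cdot176\eps=11264\eps$.

For the other constraints we use translation invariance. Fix $i$, a length $L>0$ and a level $\ell$, and write $J_\beta=[\beta-L,\beta)$. By \eqref{eq:piece}, we have $c_{J_{\beta+m}}(j)=c_{J_\beta}(j-d)$. Since $\alpha+2^{-\ell}\Z$ is a uniformly shifted grid,
\begin{equation}\label{eq:average}
\begin{aligned}
\E\sum_{r=0}^{d-1}\ \sum_{\beta\in\alpha+2^{-\ell}\Z}c_{J_\beta}(j-r)^2
&=2^\ell\sum_{r=0}^{d-1}\int_\R c_{J_\beta}(j-r)^2\,d\beta\\
&=2^\ell\int_0^m\|c_{J_\beta}\|_2^2\,d\beta\ \le\ 2^\ell m\,\min(2L,17).
\end{aligned}
\end{equation}
Taking $\ell=0$ and $L=N$, and summing over $i$, shows that the long windows contribute at most $17\eps$.

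Finally, consider the blocks on level $\ell$. By \eqref{eq:average} with $L=2^{-\ell}$, their vectors $a$ satisfy
\[
\E\sum_a a(j)^2\le\frac{2\eps}{b_\ell^2}\le2^{\ell+1}\eps .
\]
By Lemma \ref{lem:filter}, each of them has $\|a\|_2^2\le2^{1-\ell}/b_\ell^2=2/(A^2(\ell+1))$. Our choice of $A$ then gives $\exp(-c_0/\|a\|_2^2)\le4^{-(\ell+1)}$. So all the blocks together contribute at most $\sum_{\ell\ge0}2^{-(\ell+1)}\eps=\eps$.

The total is at most $c_0/2+11282\eps\le c_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:finite}]
Let $\widetilde p(n)$ be the point of $[-1/4,1/4]$ nearest to $p(n)$, and let $g_n=-x(n)-\widetilde p(n)$. This is a function of $y_1,\dots,y_{n-1}$ with values in $[-3/4,3/4]$. Theorem \ref{thm:signing} gives $y\in K$ and signs $f(n)$ with
\[
y_n=f(n)-x(n)-\widetilde p(n)\qquad\text{for all }n\in[N].
\]
Since $y\in K$, we have $\widetilde p(n)=p(n)$. Hence $z(n)=y_n+p(n)=f(n)-x(n)$, and \eqref{eq:goal} is the required bound.
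\end{proof}

\section{Arithmetic Progressions}\label{sec:ap}

\begin{proof}[Proof of Theorem \ref{thm:ap}]
Take the rows $h(d)^{-1}\mathbf 1_{r+d\Z}$ for $d\in\mathcal D$ and $0\le r<d$. They form a translation-invariant set, and each column has squared norm $\sum_dh(d)^{-2}\le1$. A progression $P$ of difference $d$ is the intersection of a residue class with an interval. The sum of squares of that row over that interval is $|P|/h(d)^2$. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:box}]
The lower bound is from \cite{FXZ24}. Let $T=\max_S(\prod_{i\in S}N_i)^{1/(|S|+1)}\ge1$. We need a coloring with discrepancy $O_s(\sqrt T)$. Progressions with one term can be ignored.

For $v\in\Z^s\setminus\{0\}$, let $L(v)$ be the largest number of terms in a progression of difference $v$ inside the box. If $L(v)\ge\max(2,t)$ for some $t>0$, then $|v_i|\le2N_i/t$ for all $i$. So the number of such $v$ is at most
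\[
\prod_{i=1}^s\Big(1+\frac{4N_i}t\Big)\le\sum_{S\subseteq[s]}\Big(\frac4t\Big)^{|S|}T^{|S|+1}=T\Big(1+\frac{4T}t\Big)^s .
\]
For $v$ with $L(v)\ge2$, let $j(v)$ be the least integer $j\ge0$ with $L(v)\ge2^{-j}T$. At most $5^s2^{sj}T$ vectors have $j(v)=j$. Hence the tolerances defined by
\[
h(v)^2=2\cdot5^s\,2^{(s+1)j(v)}\,T
\]
satisfy $\sum_vh(v)^{-2}\le1$.

Let $M=2\max_iN_i+1$. The map $n\mapsto\sum_in_iM^{i-1}$ is injective on the box and on its difference set. It sends progressions to progressions. We apply Theorem \ref{thm:ap} with $x=0$, giving the tolerance $h(v)$ to the absolute value of the image of $v$, and pull the coloring back to the box.

Let $P$ be a progression of difference $v$, and let $j=j(v)$. If $j=0$, its discrepancy is at most $Ch(v)=O_s(\sqrt T)$. If $j\ge1$, then $|P|<2^{1-j}T$, and its discrepancy is at most
\[
Ch(v)\,\omega\big(5^{-s}2^{-(s+2)j}\big)=C\sqrt{2^{1-j}T\big(1+\log(5^s2^{(s+2)j})\big)}=O_s(\sqrt T).\qedhere
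\]
\end{proof}

\section{The Convergence Criterion}\label{sec:criterion}

We now prove Theorem \ref{thm:criterion}. The implication (a)$\Rightarrow$(b) is Theorem \ref{thm:ap}, applied to a multiple of $h$.

\subsection{Rounding Gives Many Colorings}

\begin{proof}[Proof that (b) implies (c)]
Let $C$ be as in (b). Let $\mathcal B$ be the set of $C$-balanced functions $g:\{0,\dots,N-1\}\to[-3/2,3/2]$. By (b), the cube $[-1/2,1/2]^N$ is covered by $2^N$ translates of $-\mathcal B$. So $\mathcal B$ has volume at least $2^{-N}$. Take a maximal subset $\mathcal G\subseteq\mathcal B$ whose points are at pairwise $\ell_\infty$ distance at least $1/8$. Cubes of side $1/4$ around these points cover $\mathcal B$, so $|\mathcal G|\ge2^N$.

Fix an integer $T>48Ch(1)$. For $g\in\mathcal G$, let $x_g(n)=g(\lfloor n/T\rfloor)/3$ for $0\le n<TN$, and $x_g(n)=0$ elsewhere. Let $f_g$ be a rounding of $x_g$ given by (b), restricted to $0\le n<TN$.

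A progression of difference $d$ splits into at most $T$ progressions of difference $Td$. The map $n\mapsto\lfloor n/T\rfloor$ sends each of them bijectively to a progression of difference $d$. So $x_g$ is $(TC/3)$-balanced on this range, and $f_g$ is $(C+TC/3)$-balanced.

The sum of $f_g$ over $\{iT,\dots,iT+T-1\}$ is within $Ch(1)$ of $Tg(i)/3$. Thus $f_g=f_{g'}$ implies $\|g-g'\|_\infty\le6Ch(1)/T<1/8$, and so $g=g'$. We have found $2^N$ balanced colorings of an interval of length $TN$.
\end{proof}

\subsection{Divergence Makes Colorings Predictable}

\head{High-Level Idea.}
A balanced coloring has little Fourier mass near the fractions $a/d$. When the series diverges, these neighborhoods cover a constant fraction of the circle many times over. As in Szeg\H{o}'s prediction theorem, almost every sign can then be predicted from the earlier ones. The covering estimate is the classical second-moment argument of Duffin and Schaeffer \cite{DS41}.

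\begin{lemma}\label{lem:weight}
Let $h\ge1$ be nondecreasing, with $\sum_dh(d)^{-2}=\infty$. For every $B\ge10$ there are positive integers $D,L_1,\dots,L_D$ and weights $\lambda_d>0$ with $\sum_{d\le D}\lambda_dh(d)^2=1$, such that
\[
\Phi(\theta):=1+\sum_{d\le D}\lambda_d|S_{L_d}(d\theta)|^2\qquad\text{satisfies}\qquad\int_\T\log\Phi\ge\frac1{40}\log\frac B{\pi^2}.
\]
\end{lemma}

\begin{proof}
Let $L_d=\lceil Bh(d)^2\rceil$ and $\rho_d=1/(2L_d)$. The sequence $\rho_d$ is nonincreasing, and its sum diverges. Choose $D$ so that $\Psi:=\sum_{d\le D}\rho_d\ge1$. Let $U_d\subset\T$ be the union of the arcs of radius $\rho_d/d$ around the reduced fractions $a/d$. Its measure is $2\rho_d\varphi(d)/d$, where $\varphi$ is Euler's function. Put $F=\sum_{d\le D}\mathbf 1_{U_d}$.

We have $\varphi(d)/d\ge1-\sum_{p\mid d}1/p$, and $\sum_p p^{-2}<1/2$ over the primes. So $\sum_{d\le t}\varphi(d)/d\ge t/2$ for all positive integers $t$. Partial summation gives $\Psi\le\int F\le2\Psi$.

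Next let $d\ne d'$, with greatest common divisor $g$. Let $\xi$ and $\eta$ be the larger and the smaller of $\rho_d/d$ and $\rho_{d'}/d'$. The arcs around $a/d$ and $a'/d'$ can meet only if $0<\|a/d-a'/d'\|_\T\le2\xi$. This difference is a multiple of $g/(dd')$, and each value modulo $1$ arises from at most $g$ pairs $(a,a')$. So at most $4\xi dd'$ pairs of arcs meet, each in measure at most $2\eta$. Therefore $|U_d\cap U_{d'}|\le8\rho_d\rho_{d'}$, and
\[
\int F^2\le2\Psi+8\Psi^2\le10\Psi^2 .
\]
By Cauchy-Schwarz, the set $\{F\ge\Psi/2\}$ has measure at least $1/40$.

Take $\lambda_d=\rho_d/(\Psi h(d)^2)$. For $\theta\in U_d$ we have $\|d\theta\|_\T\le1/(2L_d)$, so \eqref{eq:kernel} gives
\[
\lambda_d|S_{L_d}(d\theta)|^2\ge\frac{2L_d}{\pi^2\Psi h(d)^2}\ge\frac{2B}{\pi^2\Psi}.
\]
Thus $\Phi\ge B/\pi^2$ on $\{F\ge\Psi/2\}$. Since $\Phi\ge1$ everywhere, the lemma follows.
\end{proof}

\begin{proof}[Proof that (c) implies (a)]
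Suppose that the series diverges, and fix $C$ and $\delta\in(0,1/2)$. Take $\Phi$ from Lemma \ref{lem:weight}, and write $\Phi=|\widehat Q|^2$ as in Fact \ref{fact:fr}. By choosing $B$ large, we ensure that $Q(0)^2\ge(1+2C^2)/\delta$.

Let $N\ge\max_{d\le D}dL_d$. Let $f$ be a $C$-balanced coloring of $[N]$, extended by zero to $\Z$. By Plancherel,
\[
\|Q*f\|_2^2=N+\sum_{d\le D}\lambda_d\sum_{n\in\Z}\Big(\sum_{l=0}^{L_d-1}f(n+ld)\Big)^2\le N+\sum_{d\le D}\lambda_d\cdot2N\cdot C^2h(d)^2=(1+2C^2)N .
\]
For $n\in[N]$, guess that $f(n)=-1$ if $\sum_{j\ge1}Q(j)f(n-j)\ge0$, and that $f(n)=1$ otherwise. A wrong guess forces $|(Q*f)(n)|\ge Q(0)$. So at most $\delta N$ guesses are wrong.

Each guess depends only on the earlier signs, so $f$ is determined by the set of wrong guesses. The number of $C$-balanced colorings of $[N]$ is therefore at most
\[
\sum_{i\le\delta N}\binom Ni\le\exp\big(\delta N(1+\log(1/\delta))\big).
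\]
Since $\delta$ was arbitrary, this number is $2^{o(N)}$. So (c) fails.
\end{proof}

\section{Concluding Remarks}\label{sec:conclusion}

\head{The Remaining Gap in Erd\H{o}s's Problem.}
Is there a single coloring of $\Z$ with discrepancy $O(\sqrt d)$ on all progressions of difference $d$? By Theorem \ref{thm:criterion}, such colorings would have only $2^{o(N)}$ distinct restrictions to $[N]$. No method that can also round arbitrary sequences in $[-1/2,1/2]$ can produce one. We expect that convergence of $\sum_dh(d)^{-2}$ is necessary even for a single coloring when $h$ is nondecreasing, but we cannot prove this.

\head{General Matrices.}
We use translation invariance twice. It lets one filter serve all rows in Lemma \ref{lem:filter}, and it turns bounds on rows into bounds on columns in \eqref{eq:average}. Kintali's example shows that some hypothesis is needed. Our method does not determine how prefix discrepancy grows with $n$ for general matrices with unit columns. Nor does it decide whether matrices with $m$ rows and entries in $[-1,1]$ always have prefix discrepancy $O(\sqrt m)$.

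\head{Algorithms.}
Lemma \ref{lem:split} does not give an efficient algorithm, and the infinite coloring comes from compactness. Can the $n$th sign of a coloring as in Theorem \ref{thm:ap} be computed in time polynomial in $n$?

\appendix
\section{Proof of Lemma \ref{lem:split}}\label{app:split}

We follow \cite{KL26}; only the final choice of the coefficient is different. The proof is by induction on $N$, for all dimensions $k$ at once. For $N=0$, the mean lies in the convex hull of the support. Let $N\ge1$, $v=v_N$ and $s=9/4$.

\head{Splitting.}
For a finitely supported $H:\R^k\to[0,\infty)$, define a function on $\R^k\times\{0,1\}$ by
\[
TH(\xi,0)=\tfrac12\max\{H(\xi+sv),H(\xi-sv)\},\qquad TH(\xi,1)=\tfrac12\min\{H(\xi+sv),H(\xi-sv)\}.
\]
The map $T$ preserves total mass and pointwise inequalities, and it commutes with translations of $\xi$. The distribution $TP$ on $\R^{k+1}$ has mean $(\mu,\beta)$, where
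\[
\beta=\tfrac12\big(1-\Delta(P,2sv)\big)\ge\tfrac49 .
\]
For $u\in\R^k$, let $H=\min\{P,P(\cdot-u)\}$, which has mass $1-\Delta(P,u)$. Then $TH$ has the same mass, and it lies below both $TP$ and the translate of $TP$ by $(u,0)$. Hence $\Delta(TP,(u,0))\le\Delta(P,u)$.

\head{Induction.}
Apply the induction hypothesis to $TP$ and the vectors $(v_j,0)$ for $j<N$. It gives valid $y_1,\dots,y_{N-1}$, and a distribution $P'$ on $\supp(TP)$ with mean $(\mu+\sum_{j<N}y_jv_j,\ \beta)$. In particular, $P'$ gives mass $\beta$ to the points with last coordinate $1$.

\head{Pulling Back.}
If $(\xi,0)\in\supp P'$, then at least one of $\xi\pm sv$ lies in $\supp P$, and we move the mass of $(\xi,0)$ there. These moves change the mean in $\R^k$ by $tv$ for some $|t|\le s(1-\beta)$.

If $(\xi,1)\in\supp P'$, then both points $\xi\pm sv$ lie in $\supp P$, and we may divide the mass between them as we like. It follows that $\mu+\sum_{j\le N}y_jv_j\in\conv(\supp P)$ for every $y_N$ in the interval
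\[
J=[t-s\beta,\ t+s\beta]\subseteq[-s,s].
\]
This interval is closed and has length $2s\beta\ge2$.

Let $g=g_N(y_1,\dots,y_{N-1})$. If $J$ contained neither $g-1$ nor $g+1$, it would lie in one of $[-s,g-1)$, $(g-1,g+1)$ and $(g+1,s]$. Since $|g|\le3/4$, none of these contains a closed interval of length $2$. So we can choose $y_N\in J\cap\{g-1,g+1\}$. \qed

\end{document}
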